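\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\asdim}{asdim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Nilpotent dynamics in higher dimensions: \\ Minimal sets and smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the dimension of a manifold restricts the smooth actions of discrete nilpotent and polycyclic groups on it. Our main result is that if an integer Heisenberg group is large enough compared with $n$, then in any $C^\infty$ action on an $n$-manifold, a power of its central generator is infinitely tangent to the identity along each compact minimal set. Hence no closed manifold carries faithful real-analytic actions of all finitely-generated torsion-free nilpotent groups.

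As an application of the method, we give for each $m$ a torsion-free polycyclic group which acts faithfully and analytically on $S^{m+1}$, but has no faithful $C^\infty$ action on a closed manifold of dimension $m$ or less. It follows that some two-generator left-orderable solvable group has no faithful $C^\infty$ action on any closed manifold.
\end{abstract}

\section{Introduction}

This paper concerns nilpotent groups of diffeomorphisms of manifolds of arbitrary dimension. Throughout, \emph{smooth} means $C^\infty$, manifolds have no boundary, and closed manifolds need not be connected.

In dimension one these groups are well understood. Plante and Thurston \cite{PT} proved that a nilpotent group of orientation-preserving $C^2$ diffeomorphisms of $[0,1]$ is abelian. Below $C^2$ the restriction disappears. Farb and Franks \cite{FF} embedded every finitely-generated torsion-free nilpotent group in the $C^1$ diffeomorphisms of the interval. Parkhe \cite{Parkhe} decomposed every topological action of such a group into permuted intervals and minimal pieces, showed that the stabilizer of a minimal interval acts on it as an abelian group, and deduced that the action is conjugate to a $C^{1+\alpha}$ action. The critical regularity of each group was determined by Escayola and Kleptsyn \cite{EK}. See \cite{KMST} for groups of sub-exponential growth.

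Lie groups suggest what to expect in dimension $n$. If a Lie algebra $\fl$ acts on an $n$-manifold, the elements vanishing at a given point form a subalgebra of codimension at most $n$. Two elementary facts then apply.

\begin{itemize}
\item[(A)] If $\fl$ is nilpotent, each subalgebra of codimension at most $n$ contains the $n^{th}$ derived algebra $\fl^{(n)}$. Indeed, it is joined to $\fl$ by a chain of subalgebras, each an ideal of codimension one in the next.
\item[(B)] If $\fl$ is the Heisenberg algebra of dimension $2n+1$, each subalgebra of codimension at most $n$ contains the center. Indeed, a subalgebra missing the center projects injectively to an isotropic subspace of $\R^{2n}$.
\end{itemize}

Thus a connected nilpotent Lie group acting faithfully has derived length at most $n$, as in the theorem of Epstein and Thurston \cite{ET}.

A discrete group comes with no vector fields, and much less is known. Ghys \cite{Ghys} proved that nilpotent groups of analytic diffeomorphisms of $S^2$ are metabelian, and Farb and Shalen \cite{FS} used nilpotent subgroups to restrict analytic actions of lattices in low dimensions. Polterovich \cite{Pol} and Franks and Handel \cite{FH} found obstructions in the symplectic setting and on surfaces. These arguments use fixed points supplied by the topology of the manifold or by an invariant structure. We know of no earlier obstruction for torsion-free nilpotent or polycyclic groups that holds on all closed manifolds of an arbitrary given dimension.

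For a commutative ring $R$, let $H_k(R)$ be $R^k\times R^k\times R$ with the product
$$(u,v,w)(u',v',w')=(u+u',\,v+v',\,w+w'+u\cdot v').$$
We write $H_k=H_k(\Z)$, and $z=(0,0,1)$ for the generator of its center. A diffeomorphism is \emph{flat} at a point if it fixes that point and has the same Taylor series there as the identity.

\begin{theorem}[Structure of minimal sets]
\label{Main}
For every $n\geq 1$ there is an integer $k=k(n)$ with the following property. Let $H_k$ act smoothly on an $n$-manifold $M$, and let $X\subset M$ be a compact minimal set. Then there is $q\geq 1$ such that $z^q$ is flat at every point of $X$.
\end{theorem}

Let $N_j$ be the group of $j\times j$ unitriangular integer matrices. Then $H_k\subset N_{k+2}$, and $z$ is central in $N_{k+2}$. Every action on a closed manifold has a minimal set, so we obtain the following.

\begin{corollary}
Let $M$ be a closed connected $n$-manifold, and let $G$ be $H_k$ or $N_{k+2}$, with $k\geq k(n)$. Then $G$ has no faithful real-analytic action on $M$, no faithful minimal smooth action on $M$, and no free smooth action on $M$.
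\end{corollary}

The difficulty in Theorem \ref{Main} is as follows. A large group has many elements which nearly fix a given point. But their derivatives may grow faster than any polynomial in the word length, so they need not be close to the identity on any useful neighborhood.

We get around this with dimension theory. In suitable frames the derivatives along an orbit are triangular, and the logarithms of their diagonal entries define a Lipschitz map from the group to $\R^n$. If the group has asymptotic dimension much larger than $n$, this map has large coarse fibers. Along a path in such a fiber, derivatives grow only polynomially. The pigeonhole principle then produces elements close to the identity, whose logarithms are vector fields that obey (A) and (B) with a very small error.

\subsection{Application: Polycyclic groups}

Theorem \ref{Main} gives information only on minimal sets. If the nilpotent group is normalized by enough automorphisms, the method reaches every point, and the resulting bounds are sharp.

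Let $N$ be a finitely-generated torsion-free nilpotent group. We call an action of a free abelian group $A$ by automorphisms of $N$ \emph{mixing} if no nontrivial element of $A$ has the eigenvalue $1$ on $H_1(N;\Q)$.

\begin{theorem}
\label{Derived}
Let $A\cong\Z^{n+1}$ have a mixing action on $N$. In every smooth action of $N\rtimes A$ on a closed $n$-manifold, the image of $N$ has a finite-index subgroup of derived length at most $n$. For each $n$, the value $n$ is attained by an analytic action on $S^n$.
\end{theorem}

Let $\cO$ be the ring of integers of a totally real number field of degree $m+2$. Let $A\cong \Z^{m+1}$ be a torsion-free subgroup of finite index in $\cO^\times$. It acts on $H_m(\cO)$ by $a\cdot(u,v,w)=(au,av,a^2w)$. Put
$$\Gamma_m=H_m(\cO)\rtimes A.$$

\begin{theorem}
\label{Sharp}
The group $\Gamma_m$ acts faithfully and analytically on $S^{m+1}$. In every smooth action of $\Gamma_m$ on a closed manifold of dimension at most $m$, the center of $H_m(\cO)$ has finite image.
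\end{theorem}

By inducing actions, we see that no finite-index subgroup of $\Gamma_m$ acts faithfully and smoothly on such a manifold either. The obstruction is one of smoothness: $\Gamma_m$ is poly-$\Z$, hence left-orderable, and so it acts faithfully on $[0,1]$ by homeomorphisms.

\begin{corollary}
\label{Solvable}
There is a two-generator left-orderable solvable group, of derived length at most $5$, with no faithful smooth action on any closed manifold.
\end{corollary}

\subsection{Remarks and Questions}

Parkhe's gluing theorem \cite{Gluing} turns a smooth action on a manifold with boundary into a smooth action on the double, after a topological conjugacy. So the obstructions in Section 1.1 also hold for compact manifolds with boundary.

The group $\Gamma_m$ lies in the upper-triangular subgroup of $SL_{m+2}(\cO)$, and $m+1$ is the dimension that Zimmer's conjecture predicts for this lattice. Theorem \ref{Sharp} shows that a polycyclic subgroup already forces this bound. Our use of the fibers of a map to $\R^n$ is a coarse analogue of the passage to the common kernel of the Lyapunov functionals in the work of Brown, Fisher and Hurtado \cite{BFH}. However, we use no invariant measures, superrigidity or property (T). The study of diffeomorphism groups through their elements near the identity, and the vector fields these produce, goes back to Ghys \cite{Ghys} and Nakai \cite{Nakai}.

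Theorem \ref{Main} does not give a bound on derived length for all nilpotent groups, since a group of large derived length need not contain a large Heisenberg group. Our value of $k(n)$ is effective, but far larger than (B) suggests.

\begin{question}
Can one take $k(n)=n$? If a finitely-generated torsion-free nilpotent group has a faithful analytic action on a closed $n$-manifold, is its derived length at most $n$?
\end{question}

In the proof of Theorem \ref{Sharp}, the number of derivatives needed depends on the action.

\begin{question}
Does Theorem \ref{Sharp} hold for $C^2$ actions?
\end{question}

\section{Proof of Theorems \ref{Main}, \ref{Derived} and \ref{Sharp}}

We begin with four lemmas that are used in all three proofs. We freely use Malcev's theory of nilpotent groups \cite[Chapter II]{Rag}. The letters $c$ and $C$ denote positive constants which may change from line to line. They never depend on the parameter $T$, a large integer that we often omit from the notation.

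Let a group $G$ act smoothly on an $n$-manifold $M$, preserving a nonempty compact set $X$. Fix finitely many charts $\kappa$, each with image $\R^n$, such that the sets $\{|\kappa|<1\}$ cover $X$. For each $x\in X$ choose one of them, $\kappa_x$, with $|\kappa_x(x)|<1$. Let $L(g,x)$ be the derivative of $g$ at $x$ in the charts $\kappa_x$ and $\kappa_{gx}$. Thus $L(hg,x)=L(h,gx)L(g,x)$.

Given $x$, write $L(g,x)$ as an orthogonal matrix times an upper-triangular matrix $U(g)$ with positive diagonal. Let $\beta_x(g)\in\R^n$ be the vector of logarithms of the diagonal entries of $U(g)$.

\begin{lemma}
\label{Triangular}
Let $\Sigma\subset G$ be finite. Then $|\beta_x(sg)-\beta_x(g)|$ is bounded over $s\in\Sigma$, $g\in G$ and $x\in X$. Moreover, suppose that $g_jg_{j-1}^{-1}\in\Sigma$ for $1\leq j\leq J$, and that $\{\beta_x(g_0),\ldots,\beta_x(g_J)\}$ has diameter at most $S$. Then
$$\|L(g_Jg_0^{-1},g_0x)^{\pm1}\|\leq C(1+J)^{n-1},$$
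where $C$ depends on $\Sigma$ and $S$, but not on $x$ or the path.
\end{lemma}

\begin{proof}
The triangular matrix $U(sg)U(g)^{-1}$ differs from $L(s,gx)$ by orthogonal factors. Hence it and its inverse are bounded, which gives the first assertion.

Write $U(g_j)U(g_{j-1})^{-1}=D_j+F_j$, with $D_j$ diagonal and $F_j$ strictly upper-triangular, and expand the product over $j$. Terms with $n$ or more factors $F_j$ vanish. There are at most $C(1+J)^{n-1}$ other terms. Each is bounded, because a product of consecutive $D_j$ has norm at most $e^S$. The same argument applies to the inverses.
\end{proof}

Let $f_T$ be smooth maps defined on open subsets of $\R^n$. We write $f_T=O(\epsilon_T)$ if, for every compact set and every $r$, the maps $f_T/\epsilon_T$ are defined on that set for large $T$ and have bounded $C^r$ norms there. We will use the following standard fact.

\begin{itemize}
\item[($*$)] If $J_T$ maps are all $\id+O(\epsilon_T)$, uniformly, and $J_T\epsilon_T\to0$, then their inverses are $\id+O(\epsilon_T)$ and their composition is $\id+O(J_T\epsilon_T)$.
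\end{itemize}
For the composition, iterate the bound $\|f\circ g-\id\|_{C^r}\leq\|g-\id\|_{C^r}+C_r\|f-\id\|_{C^r}$. It holds while $\|g-\id\|_{C^r}\leq1$, with the last norm taken on a larger ball.

For $x\in X$ and $\rho>0$, put $\psi_{x,\rho}(v)=\kappa_x^{-1}(\kappa_x(x)+\rho v)$. Fix a sequence $\psi_T$ of such charts. A sequence $g_T\in G$ is \emph{small} if
$$\psi_T^{-1}g_T\psi_T=\id+O(e^{-cT})$$
for some $c>0$. It is \emph{negligible} if this holds for every $c>0$.

Given a finite set $\Sigma\subset G$, we say $g$ is \emph{$\Theta$-admissible} at $x$ if $g=s_J\cdots s_1$, where $s_j\in\Sigma$, $J\leq\Theta$, and $\|L(s_j\cdots s_1,x)^{\pm1}\|\leq\Theta$ for all $j$.

\begin{lemma}
\label{Classes}
Let $x\in X$, $\Theta\geq1$ and $\rho>0$ depend on $T$, with $\rho\Theta^4\to0$. The elements that are $\Theta$-admissible at $x$ can be divided into at most $C\rho^{-2(n+n^2)}$ classes so that, for $g$ and $g'$ in the same class,
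$$\psi_{x,\rho}^{-1}\,g^{-1}g'\,\psi_{x,\rho}=\id+O(\rho\Theta^4).$$
\end{lemma}

\begin{proof}
Let $g=s_J\cdots s_1$ be admissible. Put $x_j=s_j\cdots s_1x$, $L_j=L(s_j\cdots s_1,x)$ and $\theta_j(v)=\psi_{x_j,\rho}(L_jv)$. The map $\theta_j^{-1}s_j\theta_{j-1}$ fixes $0$, and its derivative there is the identity. For $i\geq2$, its $i^{th}$ derivative is at most $C_i\rho^{i-1}\Theta^{i+1}\leq C_i\rho\Theta^3$. By ($*$),
$$\theta_J^{-1}\,g\,\psi_{x,\rho}=\id+O(\rho\Theta^4).$$
Classify $g$ by the chart $\kappa_{gx}$, by the position of $gx$ in it up to $\rho^2$, and by $L(g,x)$ up to $\rho$. This requires at most $C\rho^{-2n}(\Theta/\rho)^{n^2}\leq C\rho^{-2(n+n^2)}$ classes. For $g$ and $g'$ in one class, the transition between their final charts is affine and equals $\id+O(\rho\Theta)$. The lemma follows.
\end{proof}

The next lemma transfers facts (A) and (B) to small elements.

\begin{lemma}
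\label{Lie}
Let $\Lambda$ be a finitely-generated torsion-free nilpotent group with real Malcev Lie algebra $\fl$. Let $w\in\Lambda$ be such that $\log w$ lies in every subalgebra of $\fl$ of codimension at most $n$. If $\iota_T\colon\Lambda\to G$ are homomorphisms sending each generator to a small sequence, then $\iota_T(w)$ is negligible.
\end{lemma}

\begin{proof}
There is $\delta=e^{-cT}$ such that $\hat g:=\psi_T^{-1}\iota_T(g)\psi_T=\id+O(\delta)$ for each $g\in\Lambda$. Let $\cB$ be the algebra of sequences of real functions $f_T=O(1)$. Two sequences are identified if on each compact set they eventually agree. The group $\Lambda$ acts on $\cB$ by $f\mapsto f\circ\hat g^{-1}$. These automorphisms fix sequences of constants, and $(g-1)\cB\subset\delta\cB$.

Fix $K\geq1$. The action on $\cB/\delta^K\cB$ factors through the finite-dimensional algebra $\R[\Lambda]/I^K$, where $I$ is the augmentation ideal. By Malcev's theorem, the homomorphism from $\Lambda$ to the unipotent group $1+I/I^K$ extends to the Malcev completion. We get a representation $u\mapsto D_u$ of $\fl$ on $\cB/\delta^K\cB$, with
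$$D_{\log g}=\sum_{1\leq j<K}(-1)^{j+1}(g-1)^j/j\qquad(g\in\Lambda).$$
The logarithm of a unipotent automorphism is a derivation, and $\log\Lambda$ spans $\fl$. So every $D_u$ is a derivation, and it kills sequences of constants.

Choose $Y_u\in(\delta\cB)^n$, linear in $u$, representing the result of applying $D_u$ to the coordinate functions $v_1,\ldots,v_n$. Let $p=p_T$ be any bounded sequence in $\R^n$. Each $f\in\cB$ can be written $f=f(p)+\sum_i(v_i-p_i)h_i$, with $h_i\in\cB$ and $h_i(p)=\partial_if(p)$. Therefore
$$(D_uf)(p)=df(p)\,Y_u(p)+O(\delta^K).$$
Put $V(u)=Y_u(p)$ and $J(u)=dY_u(p)$. Applying $D_{[u,u']}=[D_u,D_{u'}]$ to the coordinate functions gives
\begin{equation}
\label{Bracket}
V([u,u'])-J(u')V(u)+J(u)V(u')=O(\delta^K).
\end{equation}

For arbitrary linear maps $V\colon\fl\to\R^n$ and $J\colon\fl\to M_n(\R)$, let $\Phi(V,J)$ be the sum of the squared norms of the left side of \eqref{Bracket}, as $u,u'$ range over a basis of $\fl$. If $\Phi(V,J)=0$, then $\ker V$ is a subalgebra of codimension at most $n$, so $V(\log w)=0$. The \L ojasiewicz inequality \cite[Section 2.6]{BCR} says that if a polynomial vanishes on the zeros of another in a closed ball, then a power of the first is bounded there by a multiple of the second, in absolute value. So there is $\ell\geq2$, independent of $K$, with
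$$|V(\log w)|^\ell\leq C\,\Phi(V,J)\qquad\text{whenever }\|V\|,\|J\|\leq1.$$
Hence $|Y_{\log w}(p)|\leq C\delta^{2K/\ell}$. Since $p$ was an arbitrary bounded sequence, this bound is uniform on compact sets.

On $\cB/\delta^K\cB$ we have $w-1=Q(w)D_{\log w}$ for some polynomial $Q$. Applying this to the coordinates gives $|\hat w^{-1}-\id|\leq C\delta^{2K/\ell}$ on compact sets. Now $K$ is arbitrary, and all derivatives of $\hat w^{-1}$ are bounded. By the interpolation inequalities, every derivative of $\hat w^{-1}-\id$ decays faster than any power of $\delta$. The same then holds for $\hat w$.
\end{proof}

An element with a negligible power at one scale need not have a periodic point, as Liouville rotations show. It does if this happens at every scale.

\begin{lemma}
\label{Gap}
Let $f$ be a smooth diffeomorphism of $M$, and fix coordinates centered at $y\in M$. Suppose there are integers $1\leq q_T\leq e^{CT}$ such that, on the ball of radius $e^{-CT}$, every $C^r$ norm of $f^{q_T}-\id$ decays faster than any exponential in $T$. Then some positive power of $f$ is flat at $y$.
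\end{lemma}

\begin{proof}
Let $v_T=f^{q_T}(0)$. Both $|v_T|$ and the Lipschitz constant of $f^{q_T}-\id$ on the ball are super-exponentially small. So for large $T$, induction on $j$ gives
$$|f^{jq_T}(0)-jv_T|\leq j|v_T|/2\qquad\text{for }j\leq e^{C(T+1)}.$$
Computing $f^{q_Tq_{T+1}}(0)$ in two ways, we find $|v_T|/q_T\leq3|v_{T+1}|/q_{T+1}$. Thus $|v_T|/q_T\leq 3^j|v_{T+j}|$ for all $j$, and so $v_T=0$ for large $T$.

Fix $r$. In the Lie group of invertible $r$-jets at $0$, the jet of $f^{q_T}$ is $\exp\xi_T$, with $\xi_T$ super-exponentially small. We have $\exp(q_{T+1}\xi_T)=\exp(q_T\xi_{T+1})$, and $\exp$ is injective near $0$. So $\xi_T/q_T$ is eventually constant, hence eventually zero.

In particular, some $f^q$ has trivial $1$-jet. For every $r$, its $r$-jet has finite order by the previous paragraph. The group of $r$-jets tangent to the identity is torsion-free, so $f^q$ is flat.
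\end{proof}

We now look for a point with many admissible elements at every scale. The following lemma and its proof are a version of Papasoglu's minimal separator argument \cite{Pap}.

\begin{lemma}
\label{Separator}
Let $\mathcal G$ be a countable locally finite graph, and let $p,R\geq1$ be integers. At least one of the following holds.
\begin{itemize}
\item The vertices can be colored with $p$ colors so that each monochromatic component has diameter at most $2R$ in $\mathcal G$.
\item Some vertex $x$ satisfies $|B(x,t)|\geq\binom tp$ for all integers $0\leq t\leq R$.
\end{itemize}
\end{lemma}

\begin{proof}
By taking a limit of colorings of finite subgraphs, we may assume $\mathcal G$ is finite. Let $Y_0$ be its vertex set. Given $Y_i$, choose $Y_{i+1}\subset Y_i$ of least cardinality such that the components of $Y_i\setminus Y_{i+1}$ have diameter at most $2R$ in $\mathcal G$. If $Y_p$ is empty, the sets $Y_i\setminus Y_{i+1}$ give the coloring.

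Otherwise take $x\in Y_p$, and put $m_i(t)=|Y_i\cap B(x,t)|$. For $t\leq R$, remove from $Y_{i+1}$ its points in $B(x,t)$, and add the points of $Y_i$ at distance $t+1$ from $x$. The new set has the same separating property. By minimality,
$$m_{i+1}(t)\leq m_i(t+1)-m_i(t).$$
Since $m_p(t)\geq1$, induction on $j$ gives $m_{p-j}(t)\geq\binom tj$.
\end{proof}

We need the Hurewicz theorem for asymptotic dimension, due to Bell and Dranishnikov \cite{BD}, in the form given in \cite[Section 4]{BDLM}. A \emph{$\lambda$-component} of a set is a maximal subset connected by steps of length at most $\lambda$.

\begin{theorem}
\label{Hurewicz}
Let $\beta\colon G\to\R^n$ be a Lipschitz map on a metric space. Suppose that for all $\lambda,S$ there is $D$ such that every $Y\subset G$ with $\diam\beta(Y)\leq S$ is a union of $p$ sets whose $\lambda$-components have diameter at most $D$. Then $\asdim G\leq n+p-1$.
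\end{theorem}

\begin{proposition}
\label{GoodPoint}
Suppose $G$ is finitely-generated and $\asdim G\geq n+p$, where $p\geq1$. There exist $y\in X$ and a finite set $\Sigma\subset G$ such that, for all large $t$, at least $\binom tp$ elements of $G$ are $t^n$-admissible at $y$ and are products of at most $t$ elements of $\Sigma$.
\end{proposition}

\begin{proof}
Give $G$ a right-invariant word metric and fix $x\in X$. By Lemma \ref{Triangular}, $\beta_x$ is Lipschitz. So the hypothesis of Theorem \ref{Hurewicz} fails for some $\lambda$ and $S$. Let $\Sigma$ be the ball of radius $\lambda$ in $G$.

For each $R$, choose $Y\subset G$ for which the hypothesis fails with $D=2\lambda R$. Join points of $Y$ at distance at most $\lambda$. Lemma \ref{Separator} gives a vertex $g_R$ whose ball of radius $t$ in this graph has at least $\binom tp$ points, for all $t\leq R$. Put $y_R=g_Rx$. By Lemma \ref{Triangular}, for each $t\leq R$ there are at least $\binom tp$ distinct elements $s_J\cdots s_1$, with $s_j\in\Sigma$ and $J\leq t$, such that
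$$\|L(s_j\cdots s_1,y_R)^{\pm1}\|\leq C(1+j)^{n-1}\qquad(j\leq J).$$

Let $y$ be the limit of a subsequence of the $y_R$. For a fixed $t$ there are finitely many words of length at most $t$, so the same words work along a further subsequence. The norms above agree up to a bounded factor with Riemannian norms of derivatives, which are continuous. Hence the same bounds hold at $y$, with a larger $C$ independent of $t$. Finally, $C(1+t)^{n-1}\leq t^n$ for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
There is an integer $b=b(n)$ with the following property. Consider a nondegenerate alternating integer form on $\Z^{2n}$ whose matrix entries have absolute value at most $h$, where $h\geq2$. Then there are $2n$ integer vectors, with entries bounded by $h^b$, on which the form is $q$ times the standard one, where $1\leq q\leq h^b$. To see this, run the symplectic Gram--Schmidt process, which uses a bounded number of arithmetic operations, and clear denominators. Put
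$$a=4n+3b+1,\qquad a'=2a(n+n^2),\qquad k=2n+a'+1.$$

The asymptotic dimension of a polycyclic group is its Hirsch length \cite{DS}, so $\asdim H_k=2k+1$. Apply Proposition \ref{GoodPoint} with $p=2k+1-n$ to get $y\in X$. Take $t=2^T$, $\Theta=t^n$, $\rho=t^{-a}$ and $\psi_T=\psi_{y,\rho}$. By Lemma \ref{Classes}, there is a set $E\subset H_k$ of at least $ct^{p-a'}$ elements, each of word length at most $Ct$, such that
$$\psi_T^{-1}g^{-1}g'\psi_T=\id+O(t^{4n-a})\qquad(g,g'\in E).$$

Let $\pi\colon H_k\to\Z^{2k}$ be the abelianization. Then $[g,g']=z^{\omega(\pi g,\pi g')}$, where $\omega$ is the standard symplectic form. Let $W$ be the real span of the vectors $\pi(g^{-1}g')$ with $g,g'\in E$, and let $d=\dim W$. The set $\pi(E)$ lies in a translate of $W$ and in a cube of side $Ct$, so it has at most $Ct^d$ points. The central coordinates of elements of $E$ are bounded by $Ct^2$. Hence $|E|\leq Ct^{d+2}$, and for large $T$,
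$$d\geq p-a'-2=k+n.$$
It follows that $\omega|_W$ has rank at least $2d-2k\geq2n$.

An alternating matrix of rank at least $2n$ has a nonsingular principal submatrix of size $2n$. So there are $g_1,\ldots,g_{2n}\in E^{-1}E$ for which the matrix $\omega(\pi g_i,\pi g_j)$ is nonsingular. Its entries are bounded by $t^3$ for large $T$. By the choice of $b$, we can form $2n$ words of length at most $2nt^{3b}$ in the $g_i$ which satisfy the relations of the standard generators of $H_n$. They define a homomorphism $\iota_T\colon H_n\to H_k$ sending the central generator to $z^{q_T}$, where $1\leq q_T\leq t^{3b}$.

By ($*$), these words are $\id+O(t^{-1})$ in the charts $\psi_T$, so they are small. By Lemma \ref{Lie} and (B), $z^{q_T}$ is negligible. Passing from $\psi_T$ to the fixed chart $\kappa_y$ changes each $C^r$ norm by a factor that is only exponential in $T$. So Lemma \ref{Gap} shows that some $z^q$ is flat at $y$.

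The set of points where $z^q$ is flat is closed, and it is invariant because $z$ is central. By minimality it contains $X$.
\end{proof}

We turn to Theorems \ref{Derived} and \ref{Sharp}. From now on $X=M$ is a closed $n$-manifold, and $G=N\rtimes A$ with $A\cong\Z^{n+1}$. We write $A$ multiplicatively, with $|\cdot|$ the sup norm.

Let $N_\R$ be the Malcev completion of $N$, and $\pi\colon N_\R\to V$ its abelianization. Then $V_\Z=\pi(N)$ is a lattice in $V$. The group $A$ preserves the Haar measures of $N_\R$ and $V$, since it preserves lattices in them. Choose a bounded Borel neighborhood $\Omega$ of the identity with $N_\R=\bigsqcup_{u\in N}\Omega u$, and normalize $\vol\Omega=1$. Choose a Euclidean norm on $V$ whose closed unit ball $\B$ contains $\pi(\Omega)$. For $b\in A$, put
$$P(b)=\B+b\B.$$

For $g\in N_\R\rtimes A$, define $[g]\in G$ by $g\in\Omega[g]$. Thus $[1]=1$, and $[g\gamma]=[g]\gamma$ for $\gamma\in G$. Let
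$$Q=\overline{\Omega\cup\Omega^{-1}}\cup\{a\in A\colon|a|\leq1\},\qquad\Sigma=G\cap\Omega^{-1}Q\Omega.$$
The set $\Sigma$ is finite, and $[sg][g]^{-1}\in\Sigma$ for every $s\in Q$. So if $g$ is a product of $j$ elements of $Q$, then $[g]$ is a product of $j$ elements of $\Sigma$. We call an element of $G$ that depends on $T$ \emph{short} if its word length in $\Sigma$ is at most $CT$.

The next proposition replaces Proposition \ref{GoodPoint}. It finds a good point in every orbit, and reaches it by a short element. We use Gale's Hex theorem \cite{Gale}: if $\{0,\ldots,T\}^{n+1}$ is colored with $n+1$ colors, then some monochromatic path, with steps of sup norm one, joins two opposite faces.

\begin{proposition}
\label{Hex}
Let $y\in M$ and $\epsilon>0$. There is $c>0$ such that, for all large $T$, we can find $b\in A$ with $|b|=T$, a short element $\gamma_T\in G$, and a set $E\subset N$ of short elements, with the following properties.
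\begin{itemize}
\item $\pi(E)\subset P(b)$ and $|\pi(E)|\geq e^{-4\epsilon T}\vol P(b)$.
\item Every sequence chosen from $E^{-1}E$ is small in the charts $\psi_T=\psi_{\gamma_Ty,\,e^{-cT}}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $A_T=\{0,\ldots,T\}^{n+1}\subset A$, and let $W$ be the closure of $\bigcup_{a\in A_T}a^{-1}(\Omega\cup\Omega^{-1})a$. Its elements have logarithms of norm at most $e^{CT}$. The group law of $N_\R$ is polynomial, so $1\leq\vol W^j\leq(je^T)^C$ with $C$ independent of $j$. Hence there is $j$, bounded independently of $T$, with
$$\vol W^{j+2}\leq e^{\epsilon T}\vol W^j.$$

Fix $\xi\in W^j$ and consider the map $a\mapsto\beta_y([a\xi])$ from $A_T$ to $\R^n$. By Lemma \ref{Triangular}, its values at adjacent points differ by at most a constant $C_0$. Using the usual brick decomposition, color $\R^n$ with $n+1$ colors so that the $C_0$-components of each color have diameter at most some $S$. Pull this coloring back to $A_T$.

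The Hex theorem gives a simple path from some $\alpha$ to some $\alpha'$, with $|\alpha'\alpha^{-1}|=T$, along which $\beta_y([a\xi])$ varies by at most $S$. It has at most $(T+1)^{n+1}$ points. By Lemma \ref{Triangular}, the element
$$[\alpha'\xi][\alpha\xi]^{-1}\quad\text{is $\Theta$-admissible at }[\alpha\xi]y,\qquad\Theta=T^{(n+1)^2}.$$
We choose the path by a fixed rule from the coloring, so that it depends measurably on $\xi$.

Next we count the triples $(\alpha,\alpha',[\alpha\xi])$. For fixed $\alpha$, each fiber of the map $\xi\mapsto[\alpha\xi]$ on $N_\R$ is a right translate of $\alpha^{-1}\Omega\alpha$. It has volume $1$, and if it meets $W^j$ it lies in $W^{j+2}$. So there are at most $(T+1)^{2n+2}e^{\epsilon T}\vol W^j$ triples. One of them, say $(\alpha,\alpha',\gamma_T)$, occurs for a set of $\xi$ of volume at least $e^{-2\epsilon T}$. The element $\gamma_T$ is short because $j$ is bounded.

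Put $b=\alpha\alpha'^{-1}$. The map $\xi\mapsto\eta=\alpha\xi\gamma_T^{-1}$ preserves volume and takes our set into $\Omega$. In this notation the admissible element is $[b^{-1}\eta]$, and its base point is $\gamma_Ty$. Apply Lemma \ref{Classes} with $\rho=e^{-cT}$, where $c=\epsilon/(2n+2n^2)$. We obtain $\Omega'\subset\Omega$, of volume at least $C^{-1}e^{-3\epsilon T}$, on which all the elements $[b^{-1}\eta]$ lie in one class. Define
$$u(\eta)=b\,[b^{-1}\eta]\in N,\qquad E=u(\Omega').$$
These elements are short. The second property holds because $\Theta$ is polynomial in $T$.

We have $u(\eta)\in b\,\Omega^{-1}b^{-1}\eta$, so $\pi(u(\eta))\in\pi(\eta)+b\B\subset P(b)$. If $\pi(u(\eta))=v$, then $\pi(\eta)\in\B\cap(v+b\B)$. Let $s_i$ be the singular values of $b$ on $V$, whose product is $1$. Since $\Omega$ is bounded, the set of such $\eta$ has volume at most
$$C\prod_i\min(1,s_i)=\frac{C}{\prod_i\max(1,s_i)}\leq\frac{C'}{\vol P(b)}.$$
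Comparing with $\vol\Omega'$ gives the first property.
\end{proof}

From now on we assume the action of $A$ is mixing. This enters only through the following variant of Katznelson's lemma \cite{Katz}.

\begin{lemma}
\label{Lattice}
There is $c_0>0$ such that, when $|b|$ is large, $e^{-c_0|b|}P(b)$ contains $\dim V$ linearly independent vectors of $V_\Z$.
\end{lemma}

\begin{proof}
By Mahler's theorem \cite[Chapter VIII]{Cassels}, the last successive minimum of a symmetric convex body, times the first minimum of its polar with respect to the dual lattice, is bounded in terms of the dimension. So it suffices to show that, for large $|b|$,
$$h:=|\ell|+|\ell\circ b|\geq e^{c|b|}$$
for every nonzero $\ell$ in the dual lattice $V_\Z^*$.

Fix a composition series $(V_i)$ of the $\Q[A]$-module $V_\Z^*\otimes\Q$, and suppose $\ell\in V_i\setminus V_{i-1}$. The quotient $V_i/V_{i-1}$ can be identified with a number field $F$, on which $A$ acts through a homomorphism $\chi$ to the algebraic units of $F$. By mixing, $\chi(a)$ is not a root of unity for $a\neq1$. The logarithmic embedding of the units has finite kernel and discrete image, and its coordinates sum to zero. Hence $|\sigma_0\chi(b)|\geq e^{c|b|}$ for some complex embedding $\sigma_0$ of $F$.

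The image $t\in F$ of $\ell$ is nonzero and lies in a fixed finitely-generated subgroup. So $\prod_\sigma|\sigma t|\geq c$, where $\sigma$ runs over all complex embeddings. Each $\sigma t$ is linear in $\ell$, so $|\sigma t|\leq Ch$. Applying this to $\ell\circ b$ gives $|\sigma_0t|\leq Che^{-c|b|}$. Thus $(Ch)^{[F:\Q]}\geq ce^{c|b|}$, as required.
\end{proof}

\begin{corollary}
\label{Recurrence}
Given $s\geq1$, apply Proposition \ref{Hex} with $\epsilon=c_0/(16s)$. For any vectors $v_1,\ldots,v_s\in V_\Z\cap e^{-c_0T/2}P(b)$, depending on $T$, there exist an integer $\mu\geq1$ and short, small elements $g_1,\ldots,g_s\in N$ with $\pi(g_i)=\mu v_i$.
\end{corollary}

\begin{proof}
Write $P=P(b)$. Since $P$ is convex and contains $\B$, we have $|2P\cap V_\Z|\leq C\vol P$. Consider the map
$$\{0,\ldots,\lfloor e^{c_0T/2}\rfloor\}\times\pi(E)^s\to(2P\cap V_\Z)^s,\qquad(j,(e_i))\mapsto(e_i+jv_i).$$
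Its domain has at least $e^{c_0T/4}(\vol P)^s$ points, so for large $T$ two of them have the same image. Their values of $j$ must differ, say by $\mu\geq1$. Then $\mu v_i\in\pi(E^{-1}E)$ for every $i$.
\end{proof}

\begin{lemma}
\label{Finite}
Let $Z$ be an $A$-invariant central subgroup of $N$. Suppose that for every $y\in M$ there are charts $\psi_T$ as in Proposition \ref{Hex}, and finitely many short, negligible sequences $w_1,\ldots,w_l$ in $Z$, which for each large $T$ generate a finite-index subgroup of $Z$. Then $Z$ acts through a finite group.
\end{lemma}

\begin{proof}
A short element of $N$ is a product of at most $CT$ conjugates of generators of $N$ by elements $a\in A$ with $|a|\leq CT$. So its logarithm has norm at most $e^{CT}$. In particular, short elements of $Z$ have coordinates bounded by $e^{CT}$ in a fixed basis of $Z$.

Fix $f\in Z$ and $y\in M$. The element $f_T=\gamma_Tf\gamma_T^{-1}\in Z$ is short. By Cramer's rule, $f_T^{q_T}=\prod_iw_i^{m_i}$ with $1\leq q_T\leq e^{CT}$ and $|m_i|\leq e^{CT}$. By ($*$), $f_T^{q_T}$ is negligible.

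Take fixed coordinates centered at $y$, and in them put $\theta=\gamma_T^{-1}\psi_T$. Since $\gamma_T$ is short, $\theta$ and $\theta^{-1}$ are defined on balls of radius $e^{-CT}$ about $0$, with $C^r$ norms at most $e^{C_rT}$. We have
$$f^{q_T}=\theta\circ(\psi_T^{-1}f_T^{q_T}\psi_T)\circ\theta^{-1},$$
and the middle factor is super-exponentially close to the identity in every $C^r$ norm. So Lemma \ref{Gap} applies, after enlarging $C$, and $y$ is periodic for $f$.

This holds for every $y$. By Montgomery's theorem \cite{Mont}, a pointwise periodic homeomorphism of a connected manifold has finite order. Applying this on each component to a power of $f$, we see that $f$ acts with finite order. Since $Z$ is finitely-generated and abelian, its image is finite.
\end{proof}

Before finishing the proofs, we describe the examples. Let $\cO\subset\R$ be the ring of integers of a totally real field, and let $A$ be a torsion-free group of units. Give the variables $x_1,\ldots,x_n$ positive integer weights $d_1,\ldots,d_n$. Consider the transformations
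\begin{equation}
\label{Examples}
x_i\mapsto a^{d_i}x_i+p_i(x_1,\ldots,x_{i-1})\qquad(1\leq i\leq n),
\end{equation}
where $a\in A$, and $p_i$ is a polynomial over $\cO$ of weighted degree less than $d_i$. They form a group $N\rtimes A$, with $N$ given by $a=1$. The group $N$ acts faithfully and unipotently on the polynomials over $\cO$ of weighted degree at most $\max d_i$. So it is finitely-generated, torsion-free and nilpotent. The eigenvalues of $a$ on its Lie algebra are positive powers of conjugates of $a$, so the action of $A$ is mixing.

Add a variable $x_0$ of weight one, fixed by the group, and use it to make each $p_i$ homogeneous of weight $d_i$. We get a polynomial action on $\R^{n+1}\setminus\{0\}$ commuting with the positive weighted dilations. The quotient by these dilations is $S^n$. The induced action on $S^n$ is analytic, and it is faithful because it restricts to \eqref{Examples} on $\{x_0>0\}$.

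\begin{proof}[Proof of Theorem \ref{Derived}]
The image of $N$ is finitely-generated and nilpotent, so it is virtually torsion-free. Hence for some $e$, the subgroup generated by the $e^{th}$ powers in $N$ has torsion-free image. This subgroup is $A$-invariant and of finite index. The rational homology $H_1$ of its image is a quotient of $H_1(N;\Q)$, so the action of $A$ on that image is mixing. Replacing $N$ by that image, we may assume $N$ acts faithfully. We must then show $N^{(n)}=1$.

Suppose not. For a group $\Lambda$, put $Z_0(\Lambda)=\Lambda^{(n)}$ and $Z_{j+1}(\Lambda)=[Z_j(\Lambda),\Lambda]$. Let $Z=Z_j(N)$ be the last nontrivial term for $N$. It is central and $A$-invariant. Let $\Lambda$ be the free nilpotent group on $d=\dim V$ generators, of the same class as $N$, and let $w_1,\ldots,w_l$ generate $Z_j(\Lambda)$.

Fix $y\in M$. Lemma \ref{Lattice} and Corollary \ref{Recurrence} give short, small elements $g_1,\ldots,g_d\in N$ whose projections span $V$. They define a homomorphism $\iota_T\colon\Lambda\to N$ whose image has finite index. The elements $\iota_T(w_i)$ are short. They generate $Z_j(\iota_T\Lambda)$, which has the same Malcev completion as $Z$, and hence finite index in $Z$. By Lemma \ref{Lie} and (A), they are negligible. So $Z$ has finite image by Lemma \ref{Finite}. This contradicts faithfulness, since $Z$ is infinite.

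For the last assertion, use \eqref{Examples} with a field of degree $n+2$ and $A$ of rank $n+1$. Consider the Lie algebra of all polynomial vector fields $\sum_i p_i(x_1,\ldots,x_{i-1})\partial_i$. Its $j^{th}$ derived algebra consists of the fields whose first $j$ components vanish, so its derived length is $n$. Finitely many fields already generate a subalgebra of derived length $n$. If the weights increase fast enough, these fields all satisfy $\deg p_i<d_i$. Then $N$ and all its finite-index subgroups have derived length $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
With $n=m+1$ and weights $(1,\ldots,1,2)$, the group \eqref{Examples} is $\Gamma_m$. This gives the action on $S^{m+1}$.

Now let $\Gamma_m$ act on a closed manifold of dimension $n\leq m$. After taking a product with a torus on which the group acts trivially, we may assume $n=m$. Here $N=H_m(\cO)$ and $V_\Z=\cO^{2m}$. Let $e_1,\ldots,e_m,f_1,\ldots,f_m$ be the standard $\cO$-basis of $V_\Z$, and let $\tau_1,\ldots,\tau_{m+2}$ be a $\Z$-basis of $\cO$.

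Fix $y\in M$, and take $b$ as in Corollary \ref{Recurrence} with $s=m(m+3)$. By Lemma \ref{Lattice}, there is a nonzero vector in $V_\Z\cap e^{-c_0T}P(b)$. Let $t\in\cO$ be a nonzero coordinate of it. The map sending a vector to one of its coordinates times a fixed vector commutes with $A$, so it takes $P(b)$ into $CP(b)$. Therefore all the vectors $te_i$ and $t\tau_jf_i$ lie in $e^{-c_0T/2}P(b)$. We obtain $\mu\geq1$ and short, small elements $g_i,h_{ij}\in N$ with
$$\pi(g_i)=\mu te_i,\qquad\pi(h_{ij})=\mu t\tau_jf_i.$$

Commutators in $N$ depend only on these projections. For each fixed $j$, we have
$$[g_i,h_{ij}]=w_j:=(0,0,\mu^2t^2\tau_j)\qquad(1\leq i\leq m),$$
and all other pairs among $g_1,\ldots,g_m,h_{1j},\ldots,h_{mj}$ commute. So these elements define a homomorphism $H_m\to N$ sending $z$ to $w_j$. By Lemma \ref{Lie} and (B), $w_j$ is negligible. The $w_j$ are short, and they generate the finite-index subgroup $\mu^2t^2\cO$ of the center. Lemma \ref{Finite} completes the proof.
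\end{proof}

\begin{proof}[Proof of Corollary \ref{Solvable}]
The group $D=\bigoplus_m\Gamma_m$ is countable, left-orderable, and solvable of derived length at most $3$. By Theorem \ref{Sharp}, it has no faithful smooth action on a closed manifold. Neumann and Neumann \cite{NN} showed that any countable group $D$ embeds in a two-generator subgroup of the unrestricted wreath product $(D\operatorname{Wr}\Z)\operatorname{Wr}\Z$. In our case this product has derived length at most $5$. It is left-orderable, since left-orderability passes to Cartesian products and extensions.
\end{proof}

\end{document}
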